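\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\X{\mathcal X}
\def\M{\mathcal M}

\begin{document}

\title{\bf Milnor classes as obstructions to homotopy lifting\footnote{{\it Key-words:}
Complete intersections, Milnor classes, equisingularity, fibrations, stratified Morse theory.
\newline {\it Mathematics Subject Classification.} Primary: 32S15, 14C17. Secondary: 32S55, 32S60, 55R05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a flat projective family of local complete intersections, with arbitrary singularities and over an arbitrary connected base, is a Hurewicz fibration if and only if the Milnor class of its fibres is constant. Each component of this class is an obstruction: for fibres of dimension $n$, the Milnor classes of dimension at least $n-j$ are constant exactly when the fibres are uniformly locally $j$-connected. The main local result bounds the homotopical connectivity of a Milnor fibre by the support of the rational vanishing cycles. We deduce a $\mu$-constant theorem for non-isolated singularities and a stable local triviality theorem. For families of arbitrary zero schemes we obtain a sufficient condition from the Milnor class of an associated hypersurface. We also show that no computable necessary and sufficient condition exists, even for Cohen--Macaulay fibres.
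\end{abstract}

\section*{Introduction}

A local complete intersection $X$ of dimension $n$ has two natural Chern classes, the Schwartz--MacPherson class and the class of its virtual tangent bundle. Their difference is, up to sign, the Milnor class $\M(X)=\sum_k\M_k(X)$. If the singularities are isolated it reduces to the sum of the Milnor numbers \cite{Suwa}.

There are by now many formulas for these classes. See \cite{Aluffi,PP} for hypersurfaces, and \cite{BLSS,AluffiCSM,CCMS} and the article \cite{CMS} of Callejas-Bedregal, Morgado and Seade for higher codimension. Much less is known about what the classes control. The Milnor number owes its importance to the theorem of L\^e and Ramanujam \cite{LR}, which says that it governs the topology of families; for isolated complete intersection singularities see \cite{CNOT}. Here we determine what the Milnor classes govern.

Earlier work on non-isolated singularities mostly concerns hypersurfaces. Massey \cite{MasseyLe} and Fern\'andez de Bobadilla \cite{FdB} showed that constancy of the L\^e numbers preserves the homotopy type of Milnor fibres and links. Fern\'andez de Bobadilla and Koll\'ar \cite{FK} derived from this a sufficient condition for a family of projective hypersurfaces to be a homotopy fibre bundle, which means that the specialization maps between whole fibres are homotopy equivalences. Their examples show that one cannot expect topological triviality. On the other hand, Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CK,CKSW} recently found homotopy fibre bundles with both smooth and singular fibres, so that property does not force the Milnor class to be constant. We show that constancy of the Milnor class is equivalent to a classical property lying between these two, the homotopy lifting property.

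Let $M$ be a projective manifold and $T$ a connected complex quasi-projective variety, possibly singular. A {\it family} is a closed subscheme $\X\subset M\times T$, with projection $\pi:\X\to T$ and fibres $X_t$. We call it an {\it lci family} if $\pi$ is flat and the fibres are local complete intersections of pure dimension $n$. They need not be reduced. Classes are compared in $H_*(M;\Z)$. The map $\pi$ is {\it $j$-regular} if it is open and its fibres are uniformly locally $j$-connected (Definition \ref{d:reg}). We prove (Theorem \ref{t:main}):

\begin{Thm}
For an lci family and $0\le j\le n$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\M_k(X_t)$ is independent of $t$ for all $k\ge n-j$;
\item[(b)] $\pi$ is $j$-regular;
\item[(c)] given a map to $T$ from a compact metric space of dimension $\le j+1$, every lift to $\X$ over a closed subset extends to a lift over a neighbourhood of that subset.
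\end{enumerate}
The total class $\M(X_t)$ is independent of $t$ if and only if $\pi$ is a Serre fibration, and then $\pi$ is a Hurewicz fibration.
\end{Thm}

Thus $\M_n,\M_{n-1},\ldots,\M_0$ are successive obstructions to lifting, and there are no others.

That a jump of the Milnor class detects the rational vanishing cycles follows quickly from Verdier's specialization theorem and perversity. The difficulty is to pass from rational cohomology to homotopy. The connectivity theorem of Kato and Matsumoto \cite{KM} and its extensions to singular spaces (see \cite{Tibar}) involve the stratified critical locus, which the Milnor classes do not control. We replace it by the support of the vanishing cycles (Theorem \ref{t:local}):

\begin{Thm}
Let $f$ be a non-zero-divisor on a complete intersection germ $(W,x)$ of dimension $n+1$, with $f(x)=0$. If the support of $\phi_f\Q_W$ has dimension $s$ at $x$, then the Milnor fibre of $f$ at $x$ is $(n-s-1)$-connected. If $x$ is not in this support, the Milnor fibre is contractible.
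\end{Thm}

The proof uses Massey's idea of ignoring invisible strata, which he developed for cohomology in \cite{Massey}, together with an estimate for Morse indices. Theorem 1 has the following applications.

\noindent{\bf i)} A $\mu$-constant theorem: an lci family is a fibration if and only if a single integer is constant (Corollary \ref{c:mu}).

\noindent{\bf ii)} The Milnor class is constant if and only if the family becomes a topological fibre bundle after multiplying the fibres by the Hilbert cube (Corollary \ref{c:Q}). This factor cannot be omitted.

\noindent{\bf iii)} In a simple abelian variety, constancy of the Euler characteristic already implies that an lci family is a fibration (Corollary \ref{c:ab}).

In the last section we drop the complete intersection hypothesis. Following \cite{CMS}, we associate to a section $s$ of a vector bundle $E$ a hypersurface $Z(\tilde s)$ in $\PP(E^\vee)$. We get (Theorems \ref{t:cayley} and \ref{t:undec}):

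\begin{Thm}
Let $s_t$, $t\in T$, be an algebraic family of non-zero sections of $E$. If $\M(Z(\tilde s_t))$ is constant, then the zero sets $Z(s_t)$ form a Hurewicz fibration over $T$. However, no algorithm decides whether a flat projective family of reduced Cohen--Macaulay varieties, defined over $\Q$, is a fibration.
\end{Thm}

\section{Vanishing cycles and visible strata}

We refer to \cite{Dimca} for perverse sheaves and to \cite{GM} for stratified Morse theory. For $j\ge-1$, a $j$-connected space is understood to be non-empty.

Let $W$ be a closed analytic subspace of an open set $U\subset\C^N$, and let $f$ be holomorphic on $U$. The Milnor fibre at $x\in W\cap f^{-1}(0)$ is
\[
F_x=W\cap B_\varepsilon(x)\cap f^{-1}(v),\qquad 0<|v|\ll\varepsilon\ll1 .
\]
The ball may be taken for any semialgebraic norm. For two nested small balls and $v$ small enough, the inclusion of the corresponding Milnor fibres is a homotopy equivalence. The complex of vanishing cycles $\phi_f\Q_W$ has stalk cohomology $\widetilde H^*(F_x;\Q)$. Its support is by definition closed.

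Suppose that $W$ is a local complete intersection of pure dimension $m$, with a complex Whitney stratification whose strata are connected. By L\^e's theorem \cite{Le}, the complex link of a stratum $S$ of dimension $d<m$ has the homotopy type of a bouquet of $\beta_S\ge0$ spheres of dimension $m-d-1$. We put $\beta_S=1$ if $d=m$. The complexes $\Q_W[m]$ and $\phi_f\Q_W[m-1]$ are perverse \cite[Chapter 5]{Dimca}.

\begin{definition}
A stratum $S$ is {\it visible} if $\beta_S>0$. We set
\[
\Lambda=\bigcup_{S\ \rm visible}\overline{T^*_SU}\subset T^*U .
\]
\end{definition}

The complex link of an invisible stratum is contractible. By Whitney's condition (a), a covector in $\Lambda$ at a point $y$ annihilates the tangent space of the stratum through $y$. We use the following two results.

\begin{theorem}[Massey {\cite[Theorem 3.4]{Massey}}]\label{t:massey}
A point $y\in W\cap f^{-1}(0)$ lies in the support of $\phi_f\Q_W$ if and only if $d_yf\in\Lambda$.
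\end{theorem}

\begin{theorem}[Goresky--MacPherson {\cite[I.3 and II.3]{GM}}]\label{t:gm}
Let $u$ be a proper stratified Morse function on $W$ with a critical point of index $\lambda$ on a stratum $S$. On crossing its value, the homotopy type of the sublevel set changes by attaching $\beta_S$ cells of dimension $\lambda+m-\dim S$.
\end{theorem}

Indeed, the Morse datum is the product of $(D^\lambda,\partial D^\lambda)$ with the pair formed by the cone on the complex link and the link itself.

\section{Milnor classes}

Let $X\subset M$ be a local complete intersection of pure dimension $n$, with normal bundle $N_X$. Let $c_*$ be MacPherson's transformation \cite{MacP}. We set
\[
c^{Vir}(X)=c(TM|_X)\,c(N_X)^{-1}\cap[X],\qquad c^{SM}(X)=c_*(\mathbf 1_X),
\]
\[
\M(X)=(-1)^n\big(c^{Vir}(X)-c^{SM}(X)\big),
\]
and we write $\M_k(X)$ for the component in $H_{2k}(M;\Z)$. Degrees refer to a fixed projective embedding of $M$, with hyperplane class $H$.

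In an lci family, $\X\subset M\times T$ is a regular embedding whose normal bundle restricts to that of each fibre. Hence $c^{Vir}(X_t)$ is independent of $t$ \cite[Chapter 10]{Ful}.

Suppose now that $T$ is a smooth curve, with local coordinate $t$ at a point $0$. Then $\X$ is a local complete intersection of dimension $n+1$, and $\Phi=\phi_t\Q_\X[n]$ is a perverse sheaf on $X_0$. Let $\chi_\Phi$ be its stalkwise Euler characteristic, so $\chi_\Phi(x)=(-1)^n(\chi(F_x)-1)$.

\begin{proposition}\label{p:jump}
For small $t\ne0$ we have
\begin{equation}\label{e:jump}
\M(X_0)-\M(X_t)=c_*(\chi_\Phi).
\end{equation}
Suppose that $\Phi\ne0$ and that its support has dimension $s$. Then $\M_k(X_0)=\M_k(X_t)$ for $k>s$, while $\deg\M_s(X_0)\ne\deg\M_s(X_t)$. Moreover $\widetilde H^{n-s}(F_x;\Q)\ne0$ for some $x\in X_0$.
\end{proposition}

\begin{proof}
Verdier's specialization theorem \cite{Verdier} says that $c^{SM}(X_t)$ is the image under $c_*$ of the function $x\mapsto\chi(F_x)$ on $X_0$. This gives (\ref{e:jump}).

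Let $Z_i$ be the $s$-dimensional components of the support. At a general point of $Z_i$ the perverse sheaf $\Phi$ is concentrated in degree $-s$, with some rank $m_i>0$. This proves the last assertion and shows that
\[
c_*(\chi_\Phi)=(-1)^s\sum_i m_i[Z_i]+\text{terms of lower dimension}.
\]
The leading term has non-zero degree.
\end{proof}

\section{Connectivity of the Milnor fibre}

Let $(W,x)$ be a complete intersection germ of dimension $n+1$, and let $f$ be a non-zero-divisor with $f(x)=0$. Using the graph of $f$ we assume that $W\subset\C\times\C^N$, with coordinates $(t,z)$, that $x=0$ and that $f=t$. We choose a Whitney stratification for which $W_0=W\cap\{t=0\}$ is a union of strata. For a real function $u$, the differential $du$ vanishes on a complex subspace if and only if $\partial u$ does.

\begin{lemma}\label{l:curve}
Split the coordinates as $z=(z',z'')$. For every point $y$ of a stratum $S$ close enough to $0$, and all real $b,c\ge0$, the following holds: if $b\,\partial|z'|^2+c\,\partial|z''|^2$ vanishes on $T_yS$, then $b|z'|^2+c|z''|^2=0$ at $y$.
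\end{lemma}

\begin{proof}
Otherwise we normalize $b+c=1$ and apply the curve selection lemma. It gives a real analytic arc $(y(\tau),b(\tau),c(\tau))$ with $y(0)=0$, consisting for $\tau>0$ of counterexamples in a single stratum. Along it, each of $|z'|^2$ and $|z''|^2$ is either identically zero or has positive derivative for small $\tau>0$. Since $b|z'|^2+c|z''|^2>0$, we get
\[
b\,\frac{d}{d\tau}|z'|^2+c\,\frac{d}{d\tau}|z''|^2>0 .
\]
This is impossible because $y'(\tau)$ is tangent to the stratum.
\end{proof}

\begin{theorem}\label{t:local}
Let $Z$ be the support of $\phi_f\Q_W$. If $x\in Z$ and $s=\dim_xZ$, then $F_x$ is $(n-s-1)$-connected. If $x\notin Z$, then $F_x$ is contractible.
\end{theorem}

\begin{proof}
If $0\in Z$, choose linear coordinates $z=(z',z'')$ with $z'\in\C^s$, such that $\{z'=0\}$ meets the tangent cone of $Z$ only at the origin. After rescaling $z'$ we have
\begin{equation}\label{e:cone}
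Z\subset\{3|z''|\le|z'|\}
\end{equation}
near $0$. If $0\notin Z$, take $z''=z$. In this case $dt\notin\Lambda$ near $0$, by Theorem \ref{t:massey}.

Fix a small $\varepsilon>0$. Let $\kappa$ be a smooth function on $\mathbb R$ which vanishes on $(-\infty,\varepsilon^2]$ and has positive derivative elsewhere. For small $v\in\C$ put
\[
u_v=|t-v|^2+\kappa(|z'|^2)+\kappa(|z''|^2),\qquad N^v_\rho=W\cap\{u_v\le\rho\}.
\]
For small $\rho$ these sets are compact and lie in $\{|z'|,|z''|<2\varepsilon\}$. The set $N^v_0$ is the Milnor fibre if $v\neq0$, and $N^0_0$ is contractible.

\medskip\noindent{\it Step 1. There is $\rho_0>0$ with the following property for all small $v$. If $y\in W$ satisfies $0<u_v(y)\le\rho_0$ and $\partial u_v(y)\in\Lambda$, then $t\ne v$ and $|z''|<\varepsilon$ at $y$. If $0\notin Z$, there is no such $y$.}

At $y$ we have
\begin{equation}\label{e:cov}
\partial u_v=a\,dt+b\,\partial|z'|^2+c\,\partial|z''|^2,
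\end{equation}
where $a=\overline{t-v}$, $b,c\ge0$ and $(a,b,c)\ne0$. Also $b=0$ unless $|z'|>\varepsilon$, and $c=0$ unless $|z''|>\varepsilon$. Lemma \ref{l:curve} therefore excludes $a=0$.

Now consider all $(y,a,b,c)$ with $y\in W$, $a\in\C$, $b,c\ge0$ and $|a|+b+c=1$, such that the right side of (\ref{e:cov}) lies in $\Lambda$ and
\[
|z'|\le2\varepsilon,\qquad \varepsilon\le|z''|\le2\varepsilon,\qquad b=0\ \text{ or }\ |z'|\ge\varepsilon .
\]
This set is proper over the $t$-disc. Suppose it had a point with $t=0$. The stratum through $y$ lies in $W_0$, so $dt$ vanishes on it, and Lemma \ref{l:curve} gives $b=c=0$. Then $dt\in\Lambda$, so $y\in Z$ by Theorem \ref{t:massey}, contrary to (\ref{e:cone}). Hence the set has no point with $|t|$ small. This proves $|z''|<\varepsilon$ when $v$ and $\rho_0$ are small.

If $0\notin Z$, it follows that $\partial u_v=a\,dt$, which is not in $\Lambda$.

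\medskip\noindent{\it Step 2. Let $0<\rho'<\rho\le\rho_0$ be stratified regular values of $u_v$. Then the pair $(N^v_\rho,N^v_{\rho'})$ is $(n-s)$-connected. If $0\notin Z$, the inclusion is a homotopy equivalence.}

Stratified Morse functions are dense \cite[I.2.2]{GM}. So for small $\eta>0$ we can choose one of the form
\[
\tilde u=u_v-\eta\,(|t|^2+|z|^2)+\theta,\qquad \|\theta\|_{C^2}\le\eta^2,
\]
on a fixed neighbourhood of $N^v_\rho$. By Thom's isotopy lemma, its pair of sublevel sets at $\rho$ and $\rho'$ is homeomorphic to $(N^v_\rho,N^v_{\rho'})$. By Theorem \ref{t:gm}, critical points on invisible strata do not change the homotopy type.

Let $y$ be a critical point of $\tilde u$ on a visible stratum $S$, with value in $[\rho',\rho]$. Then $\partial\tilde u(y)\in\Lambda$. As $\eta\to0$, such points approach the compact set
\[
\{\rho'\le u_v\le\rho,\ \partial u_v\in\Lambda\}.
\]
By Step 1 there are none for small $\eta$ if $0\notin Z$. If $0\in Z$, they satisfy $|z''|<\varepsilon$ and $|t-v|\ge\delta$, with $\delta>0$ independent of $\eta$.

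Put $d=\dim S$ and $V=T_yS\cap\ker dz'$, so that $\dim_\C V\ge d-s$. For a unit vector $w\in V$, the equation $\partial\tilde u(w)=0$ gives $dt(w)=O(\eta)$. The Levi form of $\kappa(|z'|^2)$ vanishes on $w$, and $\kappa(|z''|^2)$ is zero near $y$. Hence the Levi form of $\tilde u$ on $w$ equals
\[
|dt(w)|^2-\eta+O(\eta^2)=-\eta+O(\eta^2)<0 .
\]
Since $S$ is a complex submanifold, the Hessian $q$ of $\tilde u|_S$ therefore satisfies $q(w)+q(iw)<0$ on $V\setminus\{0\}$.

If $q$ is positive definite on a real subspace $P\subset T_yS$, then $P\cap V$ contains no complex line. So $\dim_{\mathbb R}(P\cap V)\le\dim_\C V$, and $P$ has real codimension at least $\dim_\C V$. Thus the index of $q$ is at least $d-s$. By Theorem \ref{t:gm}, every attached cell has dimension at least
\[
(d-s)+(n+1-d)=n+1-s .
\]

\medskip\noindent{\it Step 3. Conclusion.}

By Sard's theorem we may take $\rho\in(\rho_0/2,\rho_0]$ and $\rho'$ arbitrarily small. The compact semianalytic set $N^v_0$ is a neighbourhood deformation retract in $W$. So for small $\rho'$ the set $N^v_{\rho'}$ deforms into $N^v_0$ inside $N^v_\rho$, keeping $N^v_0$ fixed. By Step 2 the pair $(N^v_\rho,N^v_0)$ is $(n-s)$-connected, and it is $k$-connected for all $k$ if $0\notin Z$.

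On the other hand $N^0_0$ is contractible, so it has a neighbourhood which contracts inside $N^0_{\rho_0/4}$. For small $v$ this neighbourhood contains $N^v_0$, and $N^0_{\rho_0/4}\subset N^v_\rho$. Thus the inclusion $N^v_0\subset N^v_\rho$ is null-homotopic. It is bijective on $\pi_i$ for $i\le n-s-1$, and for all $i$ if $0\notin Z$. The theorem follows.
\end{proof}

\section{Milnor classes and lifting properties}

\begin{definition}[see \cite{Ungar}]\label{d:reg}
The map $\pi:\X\to T$ is {\it $j$-regular} if it is open and every neighbourhood $U$ of a point $x\in\X$ contains a neighbourhood $V$ of $x$ with the following property: for all $t\in T$ and $0\le i\le j$, every map $S^i\to V\cap X_t$ is null-homotopic in $U\cap X_t$.
\end{definition}

By the {\it Milnor fibres of $\pi$ along curves} we mean the Milnor fibres of $\X\times_TC\to C$, at all points, for all morphisms $C\to T$ from smooth algebraic curves. The next two propositions hold for any family, flat or not.

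\begin{proposition}\label{p:curves}
Let $j\ge0$. The map $\pi$ is $j$-regular if and only if its Milnor fibres along curves are $j$-connected.
\end{proposition}

\begin{proof}
The property of being $j$-regular is preserved by base change. Over a smooth curve it implies that the Milnor fibres are non-empty, and that spheres of dimension $\le j$ in a smaller Milnor fibre contract in a larger one. Since the inclusion is a homotopy equivalence, the Milnor fibres are $j$-connected.

Conversely, suppose first that $T$ is a smooth curve. Milnor balls then provide the neighbourhoods in Definition \ref{d:reg}, so $\pi$ is $j$-regular. We record a consequence near a point $0\in T$. Since $\pi$ is proper and open, $X_t\to X_0$ in the Hausdorff metric. By compactness of $X_0$, small spheres of dimension $\le j$ in $X_t$ bound small discs in $X_t$, uniformly as $t\to0$. Extending over the successive skeleta of a fine triangulation, we obtain:

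\begin{quote}
$(*)$ For every $\eta>0$ there is $\delta>0$ as follows. Let $|t|,|t'|<\delta$, and let $(K,K_0)$ be a compact polyhedral pair of dimension $\le j+1$. If $g:K\to X_t$ is a map and $g_0:K_0\to X_{t'}$ is $\delta$-close to $g|_{K_0}$, then $g_0$ extends to a map $K\to X_{t'}$ which is $\eta$-close to $g$.
\end{quote}

Now let $T$ be arbitrary and let $x\in X_o$. In an affine chart of the ambient projective space, take small closed balls $B_1\subset B_2\subset B_3$ centred at $x$, with distinct radii and with $X_o\cap B_2$ contractible. Call $t\in T$ {\it bad} if $X_t\cap B_1$ is empty, or if some sphere of dimension $\le j$ in it does not contract in $X_t\cap B_3$. We must show that $o$ is not a limit of bad points.

By Hardt's triviality theorem for semialgebraic pairs \cite[Theorem 9.3.2]{BCR}, the bad set is semialgebraic. If $o$ is in its closure, there is a semialgebraic arc of bad points tending to $o$. The coordinates of this arc are algebraic functions of one parameter, so it lies in a complex algebraic curve. After pulling back to the normalization of that curve, we may assume that $T$ is a smooth curve and $o=0$.

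For small $t$ the set $X_t\cap B_1$ is then non-empty. By $(*)$ with $K_0=\emptyset$, a map $g:S^i\to X_t\cap B_1$ with $i\le j$ is close to a map $S^i\to X_0\cap B_2$. The latter extends to $D^{i+1}\to X_0\cap B_2$. By $(*)$ for the pair $(D^{i+1},S^i)$, the map $g$ extends to $D^{i+1}\to X_t\cap B_3$. So no small $t$ is bad, a contradiction.
\end{proof}

\begin{proposition}\label{p:fib}
The following are equivalent: $\pi$ is a Serre fibration; $\pi$ is a Hurewicz fibration; the Milnor fibres of $\pi$ along curves are contractible.
\end{proposition}

\begin{proof}
We may assume $\X\ne\emptyset$. If the Milnor fibres are contractible, $\pi$ is $j$-regular for all $j$ by Proposition \ref{p:curves}. Being open and closed, it is onto. Ungar \cite[Theorem 1]{Ungar} proved that a $j$-regular perfect map from a complete metric space $\X$ onto a locally equiconnected space $T$, with $\dim(\X\times T)\le j$, is a Hurewicz fibration. This applies because $\X$ and $T$ are locally compact polyhedra.

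Suppose that $\pi$ is a Serre fibration. By base change we may take $T$ to be a smooth curve. Let $I=[0,\delta]$ be a segment in a local coordinate, and let $K=\pi^{-1}(I)$. The graph of $\pi$ is a subpolyhedron and a deformation retract of $K\times I$. So there is a map $\lambda:K\times I\to K$ with
\[
\pi(\lambda(y,\tau))=\tau,\qquad\lambda(y,\pi(y))=y .
\]
Given $x\in X_0$, let $h_\sigma$, $0\le\sigma\le1$, contract a neighbourhood of $x$ in $K$ to $x$, keeping $x$ fixed. For a small neighbourhood $V$ of $x$, the homotopy
\[
y\longmapsto\lambda(h_\sigma(y),\pi(y))
\]
contracts $V\cap X_t$ inside $X_t$ to the point $\lambda(x,t)$. By continuity it stays in any prescribed neighbourhood of $x$ if $V$ is small enough. Thus the inclusion of a smaller Milnor fibre in a larger one is null-homotopic, and $F_x$ is contractible.
\end{proof}

From now on we simply say {\it fibration}.

\begin{theorem}\label{t:main}
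For an lci family and $0\le j\le n$, conditions {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem 1 are equivalent to each other and to:
\begin{enumerate}
\item[(d)] $\deg\M_k(X_t)$ is independent of $t$ for all $k\ge n-j$.
\end{enumerate}
For $j=n$ they hold if and only if $\pi$ is a fibration.
\end{theorem}

\begin{proof}
Clearly (a) implies (d). Assume (d), and pull the family back to a smooth curve. By Proposition \ref{p:jump}, the vanishing cycles on each fibre are zero or have support of dimension at most $n-j-1$. By Theorem \ref{t:local} the Milnor fibres are $j$-connected, and they are contractible if $j=n$. Proposition \ref{p:curves} gives (b). For $j=n$, Proposition \ref{p:fib} shows that $\pi$ is a fibration. Conversely, these two propositions show that a fibration satisfies (b) for every $j$.

Assume (b). The Milnor fibres along curves are then $j$-connected. In Proposition \ref{p:jump} this forces $\Phi=0$ or $n-s>j$. Hence $\M_k$ is locally constant along every smooth curve for $k\ge n-j$. Any two points of $T$ are joined by a chain of curves, so (a) holds.

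That (b) implies (c) is Michael's selection theorem \cite[Theorem 1.2]{Michael}. It gives neighbourhood extensions of selections, over spaces of dimension $\le j+1$, for lower semicontinuous and uniformly locally $j$-connected families of closed subsets of a complete metric space.

Assume (c). Applied to convergent sequences, it shows that $\pi$ is open. If (b) failed, there would be a point $x$, a neighbourhood $U$, and maps $g_m:S^i\to X_{t_m}$ with $i\le j$ which converge to $x$ and do not contract in $U\cap X_{t_m}$. Let $K$ be the one-point compactification of a disjoint union of discs $D^{i+1}_m$. Send $D^{i+1}_m$ to $t_m$ and $\infty$ to $\pi(x)$. The $g_m$ and $x$ define a lift over a closed subset. An extension to a neighbourhood maps almost all the discs into $U$, a contradiction.
\end{proof}

\section{Applications}

In this section $\pi:\X\to T$ is an lci family.

\subsection{A $\mu$-constant theorem}

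Define
\[
\mu(X)=\int(1+3H)^{-1}\cap\M(X)=\sum_k(-3)^k\deg\M_k(X).
\]
For isolated singularities this is the sum of the Milnor numbers.

\begin{corollary}\label{c:mu}
Over a smooth curve, $\mu(X_0)\ge\mu(X_t)$ for small $t$. Over any base, $\pi$ is a fibration if and only if $\mu(X_t)$ is independent of $t$.
\end{corollary}

\begin{proof}
By (\ref{e:jump}) and Theorem \ref{t:main}, it suffices to show that
\[
\int(1+3H)^{-1}\cap c_*(\chi_\Phi)>0
\]
for every perverse sheaf $\Phi\ne0$. The characteristic cycle of $\Phi$ is effective and non-zero \cite[Chapter 5]{Dimca}. So $c_*(\chi_\Phi)$ is a positive combination of signed Mather classes $(-1)^ec^{Ma}(Y)$, where $Y$ is irreducible of dimension $e$. By Piene's formula \cite{Piene},
\[
c^{Ma}(Y)=\sum_{m=0}^e(-1)^{e-m}(1+H)^{m+1}\cap[P_m],
\]
where $P_m$ is the general polar variety of dimension $m$ and $P_e=Y$. The coefficient of $H^m$ in $(1+H)^{m+1}/(1+3H)$ is $(1-(-2)^{m+1})/3$. Hence
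\[
(-1)^e\int(1+3H)^{-1}\cap c^{Ma}(Y)=\sum_{m=0}^e\frac{2^{m+1}+(-1)^m}{3}\,\deg P_m>0.\qedhere
\]
\end{proof}

\subsection{Stable local triviality}

Let $I^\infty$ be the Hilbert cube.

\begin{corollary}\label{c:Q}
The class $\M(X_t)$ is constant if and only if $\X\times I^\infty\to T$ is a locally trivial fibre bundle.
\end{corollary}

\begin{proof}
Chapman and Ferry \cite{CF} proved that a proper Hurewicz fibration with compact ANR fibres, over a finite-dimensional locally compact polyhedron, becomes locally trivial after multiplication by $I^\infty$. Conversely, $\X$ is a retract of $\X\times I^\infty$ over $T$, so it is a Serre fibration if the latter is a bundle. Now apply Theorem \ref{t:main}.
\end{proof}

\begin{remark}
The factor $I^\infty$ is needed. Consider the cubics
\[
X=\{x_1q_1(y)+x_2q_2(y)+x_3q_3(y)=0\}\subset\PP^5,
\]
where the $q_i$ are ternary quadratic forms with no common zero. Blowing up the plane $P=\{y=0\}$ gives $p:\widetilde X\to X$ with exceptional divisor $D$. Both $\widetilde X$ and $D$ are projective bundles over $\PP^2$, and they vary in smooth families. Since
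\[
\mathbf 1_X=p_*\mathbf 1_{\widetilde X}-p_*\mathbf 1_D+\mathbf 1_P,
\]
the Milnor class is constant, so these cubics form a Hurewicz fibration. By \cite[Example 19]{FK}, this family is not topologically locally trivial.
\end{remark}

\subsection{Homology fibre bundles}

The examples of \cite{CK,CKSW} have constant homology and non-zero vanishing cycles. This cannot happen in a simple abelian variety.

\begin{corollary}\label{c:ab}
If $M$ is a simple abelian variety, then $\pi$ is a fibration if and only if $\chi(X_t)$ is independent of $t$.
\end{corollary}

\begin{proof}
We may assume $n<\dim M$. Along a smooth curve we have
\[
\chi(X_t)-\chi(X_0)=(-1)^n\chi(X_0,\Phi).
\]
On a simple abelian variety, a perverse sheaf with zero Euler characteristic is a shifted local system \cite{KW}. As $\Phi$ is supported on $X_0\ne M$, constancy of $\chi$ gives $\Phi=0$. Now apply (\ref{e:jump}) and Theorem \ref{t:main}. The converse is clear.
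\end{proof}

\section{General case}

Let $E$ be a vector bundle of rank $r$ on the connected manifold $M$. Let $s_t$, $t\in T$, be an algebraic family of sections, none identically zero. We make no assumption on the zero schemes $X_t=Z(s_t)$. Locally on $T$, every family of proper subschemes of $\PP^N$ has this form. As in \cite{CMS,AluffiCSM}, the section $s_t$ defines a hypersurface $Z(\tilde s_t)\subset\PP(E^\vee)$. If $s_t=(f_1,\ldots,f_r)$ locally, its equation is $\sum w_if_i=0$. These hypersurfaces form an lci family.

We need one more known fact \cite{BMM,PP}. For a hypersurface $\{G=0\}$ in a manifold, the set $\Lambda$ of Section 1 consists of all limits, at points of the hypersurface, of multiples of $dG$ at nearby points of the manifold.

\begin{theorem}\label{t:cayley}
If $\M(Z(\tilde s_t))$ is independent of $t$, then the family $X_t$ is a fibration.
\end{theorem}

\begin{proof}
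By Proposition \ref{p:fib} we may assume that $T$ is a smooth curve, and we must show that $F_x$ is contractible for $x\in X_0$. Choose coordinates $z$ on $M$ at $x$, and write $s_t=f(t,z)$.

By Proposition \ref{p:jump} the hypersurface family has no vanishing cycles. By Theorem \ref{t:massey} and the fact just recalled, $dt$ is not a limit of multiples of $d(w\cdot f)$ at any point of $\{x\}\times\PP^{r-1}$. By compactness there is $A>0$ such that, near $(0,x)$,
\[
|w\cdot\partial_tf|\le A\big(|w\cdot\partial_zf|+|w|\,|f|\big)\qquad\text{for all }w\in\C^r.
\]
The right side is the support function of the convex set
\[
\{\partial_zf\cdot\xi+e:\ |\xi|\le A,\ |e|\le A|f|\},
\]
so this set contains $\partial_tf$. A partition of unity now gives a smooth field $\xi$ on $\{f\ne0\}$ with
\[
|\xi|\le A,\qquad|\partial_tf-\partial_zf\cdot\xi|\le2A|f| .
\]
For small real $t>0$, let $\Psi$ be the flow of $\partial_t-\xi$ from time $0$ to time $t$. Near $x$ it maps the complement of $X_0$ diffeomorphically to that of $X_t$. It moves points by at most $At$, and changes $|f|$ by a factor between $e^{-2At}$ and $e^{2At}$.

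Let $B$ be a small Milnor ball. Triangulate $M$ so that $X_0$ is a full subcomplex, $x$ is a vertex, and the closed star of $x$ lies in the interior of $B$. Let $B_1$ be a closed ball centred at $x$ inside the open star. A point of the open star has the form $(1-\sigma)a+\sigma b$ with $0\le\sigma<1$, where $a$ lies in the face of its simplex contained in $X_0$ and $b$ lies in the opposite face. For $\sigma_0>0$, let $k$ be the map replacing $\sigma$ by $\min(\sigma,\sigma_0)$. It is the identity near $X_0$ and preserves the complement of $X_0$.

For small $t$, the map $\Psi\circ k\circ\Psi^{-1}$ is defined on $B_1\setminus X_t$ and is the identity near $X_t$. So it extends continuously to $B_1$. Its image stays in a fixed compact subset of the interior of $B$, and lies arbitrarily close to $X_t$ if $\sigma_0$ is small. Composing with a neighbourhood retraction onto $X_t$, we get a map $B_1\to X_t\cap B$ which is the identity on $X_t\cap B_1$. Hence $X_t\cap B$ is non-empty, and the inclusion $X_t\cap B_1\subset X_t\cap B$ is null-homotopic. This inclusion is a homotopy equivalence, so $F_x$ is contractible.
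\end{proof}

The degrees of Schwartz--MacPherson classes can be computed from equations \cite{AluffiComp}. The next result shows that Theorem \ref{t:main} has no computable analogue for Cohen--Macaulay varieties.

\begin{theorem}\label{t:undec}
Let $n\ge5$. Consider flat projective families over $\C$, defined over $\Q$, whose fibres are reduced and Cohen--Macaulay of dimension $n$. No algorithm decides which of them are fibrations. This remains true among the families whose Milnor fibres are all $\Z$-acyclic, and whose class $c^{SM}(X_t)$ is therefore constant.
\end{theorem}

\begin{proof}
By Novikov's theorem \cite[\S10]{VKF}, there is a computable sequence of triangulated PL homology $n$-spheres for which simple connectivity is undecidable. Remove an open $n$-simplex from each. We get $\Z$-acyclic triangulated manifolds $K$ with boundary, for which contractibility is undecidable.

Let $K$ have $m$ vertices, and let $A_K\subset\C^m$ be the union of the coordinate subspaces given by its faces. It is Cohen--Macaulay of dimension $n+1$ by Reisner's criterion \cite{Reisner}. Put
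\[
X_t=\{[x_0:x]\in\PP^m:\ x\in A_K,\ x_1+\cdots+x_m=tx_0\}.
\]
The linear equation is a non-zero-divisor on the coordinate ring of $\C\times A_K$. So the $X_t$ are Cohen--Macaulay and have the same Hilbert polynomial, and the family is flat. They are generically reduced, hence reduced.

At a point with $x_i\ne0$ for some $i\ge1$, some other homogeneous coordinate is also non-zero, and we normalize that one to $1$. Near this point, membership in $A_K$ does not depend on $x_i$, and the linear equation can be solved for $x_i$. So the family is locally an analytic product there.

The only remaining point is $[1:0]\in X_0$. Its Milnor fibre is
\[
A_K\cap B_\varepsilon\cap\{x_1+\cdots+x_m=t\}.
\]
Moving $x$ along a segment to $t\,(|x_1|,\ldots,|x_m|)/\sum|x_i|$ retracts this set onto a copy of $K$. Thus every Milnor fibre along a curve is either contractible or homotopy equivalent to $K$, and all of them are acyclic. By Proposition \ref{p:fib}, the family is a fibration if and only if $K$ is contractible.
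\end{proof}

\end{document}
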